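\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\oo}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\M}[1]{\mathrm{#1}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\QD}[1]{\Q_{\mathrm D}(#1)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
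\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Riemann--Roch in Deligne cohomology for complex spaces]{The Riemann--Roch formula in Deligne cohomology for singular complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the Grothendieck--Riemann--Roch formula in rational Deligne cohomology for proper flat local complete intersection morphisms between complex spaces, which may be singular, non-reduced, non-compact and non-K\"ahler. The formula holds in all degrees, with supports, and for higher K-theory. In degree two it computes the determinant of the cohomology.
\end{abstract}
\maketitle

\section{Introduction}

Grothendieck's Riemann--Roch theorem was first proved for smooth quasi-projective varieties \cite{BS}. It was then extended to projective local complete intersection morphisms between singular schemes \cite{SGA}, and to higher K-theory \cite{Gi}. These proofs factor the morphism through a projective space, so analytic geometry calls for other methods. The analytic formula is known in Hodge cohomology for manifolds \cite{OTT} (see also \cite{CS}), in topological K-theory for complex spaces \cite{L}, and in Bott--Chern cohomology for compact manifolds \cite{BSW}.

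\medskip
These theories do not determine a holomorphic line bundle up to torsion. Deligne cohomology does, at least on compact spaces. In rational Deligne cohomology, Grivaux proved the formula for projective morphisms of compact manifolds \cite{G1}, and Wu did the same in rational Bott--Chern cohomology \cite{W}. For projective families of schemes, Eriksson and Freixas i Montplet lift its component of degree two to a canonical isomorphism \cite{EF}. Without projectivity, the closest results we know in the literature are the variation formulas of Teleman \cite{T} and of Grivaux. The latter can be stated as follows.

\begin{theorem}\cite{G2}\label{var}
Let $f\colon X\to Y$ be a proper submersion of complex manifolds, and let $(\cE_t)$ be a holomorphic family of vector bundles on $X$ over the unit disc. Then the difference between $\M c_1(\det \M Rf_*\cE_t)$ and $[f_*\{\ch(\cE_t)\,\td(\M T_{X/Y})\}]^{(2)}$ in $\M H^2_{\M D}(Y,\Q(1))$ does not depend on $t$.
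\end{theorem}

We show that this difference vanishes, that the same is true in every degree, and that neither the base nor the fibers need be smooth.

Our complex spaces are Hausdorff, second countable and of bounded embedding dimension. They need not be reduced. A morphism is \emph{flat l.c.i.\ of relative dimension $n$} if it is flat and its fibers are local complete intersections of pure dimension $n$. Its cotangent complex $\M L_{X/Y}$ is then perfect, with dual $\M T_{X/Y}$. For a closed subset $Z$ of $X$, we write $\M K_i^Z(X)$ for the K-groups of the category of perfect complexes supported in $Z$. Deligne cohomology is defined with K\"ahler differentials. The Chern character and the Gysin morphism $f_*$ are constructed in \S\ref{del}; on manifolds they are the usual ones.

\begin{theorem}\label{main}
Let $f\colon X\to Y$ be a flat l.c.i.\ morphism of complex spaces of relative dimension $n$, and let $Z$ be a closed subset of $X$ which is proper over $Y$. For all $i,p\geq0$ and every $x$ in $\M K_i^Z(X)$,
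\[
\ch_p(f_*x)=f_*\,[\ch(x)\,\td(\M T_{X/Y})]_{p+n}\qquad\text{in }\M H^{2p-i}_{\M D}(Y,\Q(p)),
\]
where $[\,\cdot\,]_q$ is the component in $\M H^{2q-i}_{\M D,Z}(X,\Q(q))$.
\end{theorem}

For determinant bundles this gives the following statement, which contains Theorem \ref{var}.

\begin{theorem}\label{det}
Let $f\colon X\to Y$ be a proper flat l.c.i.\ morphism of complex spaces of relative dimension $n$. For every perfect complex $\cE$ on $X$,
\[
\M c_1(\det \M Rf_*\cE)=f_*\,[\ch(\cE)\,\td(\M T_{X/Y})]_{n+1}\qquad\text{in }\M H^2_{\M D}(Y,\Q(1)).
\]
If $Y$ is compact, this is an equality in $\M{Pic}(Y)\otimes\Q$.
\end{theorem}

Such an equality cannot be tested on manifolds. If $Y$ is a cuspidal cubic, for instance, $\M{Pic}^0(Y)=\C$ is killed by every morphism from a manifold to $Y$. Note also that if $X$ is smooth over $Y$, Theorem \ref{main} applies to every $Y$-flat coherent sheaf with proper support, however singular that support is. Between manifolds, supports allow us to remove flatness.

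\begin{theorem}\label{man}
For every proper holomorphic map $f\colon X\to Y$ of complex manifolds, every $i\geq0$ and every $x$ in $\M K_i(X)$, we have $\ch(f_*x)\,\td(\M T_Y)=f_*(\ch(x)\,\td(\M T_X))$ in rational Deligne cohomology.
\end{theorem}

We obtain no information on torsion, and we do not treat general non-flat l.c.i.\ morphisms between singular spaces.

\medskip
The proof builds on three earlier ideas. The first is due to Clausen and Scholze (see \cite{Cl}): direct images become local on the source if one uses Efimov's K-theory \cite{E} of a category of nuclear modules. We work with an elementary substitute for their categories, and we do not need to compute its K-theory. The second is the principle behind \cite{G2}: a Deligne class with vanishing Hodge component is rigid. We apply it to sheaves of bundles, where rigidity leaves only topological information. The third is Nori's use of the involution of $X\times_YX$ \cite{N}, which K\"ock carried over to higher K-theory \cite{Ko} and R\"ossler to determinants \cite{R}. As our fibers are singular, a derived Rees algebra replaces the blow-up of the diagonal.

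\medskip
In \S\ref{dir} we localize direct images. In \S\ref{del} we set up Deligne cohomology and prove the formula for classes of top weight (Proposition \ref{top}). In \S\ref{ad} we compare direct images with the second Adams operation. The three theorems are deduced in \S\ref{pf}.

\section{Holomorphic direct images}\label{dir}

Derived categories are stable $\infty$-categories, and from now on $f_*$, $f_!$ and $\otimes$ are derived. We write $\pi_k=\mathcal H^{-k}$. If $V$ is locally closed, $M_V$ is the extension by zero of $M|_V$. Hochschild and cyclic homology are taken over $\Q$. For a sheaf of rings $\cR$, the symbols $\M K(\cR)$, $\HH(\cR)$ denote the associated sheaves of spectra.

Let $f\colon X\to Y$ be a morphism of complex spaces. Locally, $X$ is a closed subspace of the product of a polydisc with an open subset of $Y$. A complex on $X$ is \emph{$Y$-perfect} if it is perfect on such products. Equivalently, it has locally bounded coherent cohomology and locally finite Tor-dimension over $\oo_Y$. If its support is proper over $Y$, its direct image is perfect by Grauert's theorem, and the base change and projection formulas hold. If $f$ is flat, perfect complexes are $Y$-perfect. This defines the map $f_*\colon\M K_i^Z(X)\to\M K_i(Y)$ of Theorem \ref{main}.

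\begin{lemma}\label{van}
If the fibers of $f$ have dimension at most $n$, then $\M R^kf_!M=0$ for every $\oo_X$-module $M$ and every $k>n$. Hence $\M R^nf_!$ is right exact on $\oo_X$-modules, and $U\mapsto\M R^nf_!M_U$ is a cosheaf.
\end{lemma}

\begin{proof}
The functor $f_!$ has finite cohomological dimension and commutes with sums. So it suffices to resolve $M$ on the left by sums of modules which satisfy the conclusion. If $X=\C^n\times Y$, use the modules $\oo_{D\times W}$ with $D$ a polydisc; by Laurent expansion their direct images lie in degree $n$. In general, use modules $N_U$ where $U$ is finite over an open subset of $\C^n\times Y$.
\end{proof}

\subsection{Smoothing operators}
Let $\fs$ be the Fr\'echet space of rapidly decreasing sequences, and let $J=\fs\,\widehat\otimes\,\fs$ be the algebra of rapidly decreasing matrices. For $N=\fs$ or $J$, let $\oo_X\langle N\rangle$ be the sheaf $U\mapsto\oo(U)\,\widehat\otimes\,N$, and put $\cF\langle N\rangle=\cF\otimes_{\oo_X}\oo_X\langle N\rangle$. The functor $\widehat\otimes\,N$ is exact on Fr\'echet spaces. Applying this to presentations and to \v Cech complexes of coherent sheaves gives two standard facts: $\oo_X\langle N\rangle$ is flat over $\oo_X$, and
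\begin{equation}\label{kun}
f_*(\cF\langle N\rangle)\simeq(f_*\cF)\langle N\rangle
\end{equation}
if $\cF$ is $Y$-perfect with proper support.

Put $\cJ_X=\oo_X\langle J\rangle$, and let $\cA_X=\oo_X\oplus\cJ_X$ be the $\oo_X$-algebra obtained by adding a unit. Then $\oo_X\langle\fs\rangle=\cA_Xe$, where $e$ is the first diagonal matrix unit. A \emph{damping matrix} is a diagonal element $\delta$ of $J$ with positive diagonal entries. We write $\delta<\delta'$ if $\delta\in J\delta'$.

\begin{lemma}\label{fac}
Damping matrices form a directed set, and $\cJ_X=\bigcup_\delta\cJ_X\delta=\bigcup_\delta\cA_X\delta$. The ideal $\cJ_X$ is idempotent, and it is flat over $\cA_X$ on both sides.
\end{lemma}

\begin{proof}
Let $(a_{kl})$ be a section of $\cJ_X$ on $U$, and let $\|\cdot\|_m$ be increasing seminorms defining the topology of $\oo(U)$. For each $m$, the sequence $l\mapsto\sup_k(kl)^m\|a_{kl}\|_m$ is rapidly decreasing. Countably many rapidly decreasing sequences are all $O(\delta_l)$ for a single $\delta$, and then $a\delta^{-1}$ lies in $\cJ_X(U)$. This gives the first sentence and $\cJ_X^2=\cJ_X$. Each $\cA_X\delta$ is free of rank one, which gives flatness on the left. Transposition gives the other side.
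\end{proof}

For $S$ locally closed in $X$, let $\cD(S)\subset\M D(S,\cA_X)$ be the kernel of $\oo_X\otimes_{\cA_X}-$. Recall that a functor is \emph{strongly continuous} if it has a right adjoint commuting with sums. By Lemma \ref{fac},
\begin{equation}\label{ses}
\cD(S)\longrightarrow\M D(S,\cA_X)\longrightarrow\M D(S,\oo_X)
\end{equation}
is a short exact sequence of dualizable categories and strongly continuous functors, the right adjoint of the inclusion being $\cJ_X\otimes_{\cA_X}-$. The category $\cD(X)$ is generated by the sheaves $\cJ_V$, for $V$ in any basis of open sets. For a morphism $u\colon X'\to X$, let $u^*$ denote extension of scalars to $\cA_{X'}$. Lemma \ref{fac} gives $u^*\cJ_V=\cJ_{u^{-1}V}$.

\begin{proposition}\label{sc}
Let $\cF$ be a $Y$-perfect complex on $X$. For every compact subset $C$ of $Y$, the formula $\Phi_\cF(M)=f_!(\cF\otimes_{\oo_X}M)$ defines a strongly continuous functor $\cD(f^{-1}C)\to\cD(C)$. If $f$ is flat, $\Phi_{\oo_X}$ commutes with base change.
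\end{proposition}

\begin{proof}
Call a directed system $(c_\lambda)$ \emph{compact} if, for every family $(M_k)$, the cones of
\[
\textstyle\bigoplus_k\M{RHom}(c_\lambda,M_k)\longrightarrow\M{RHom}(c_\lambda,\bigoplus_kM_k)
\]
form a pro-zero system. Compact systems are stable under shifts and cones. Let $\Phi$ have a right adjoint $R$, and suppose that $(c_\lambda)$ and $(\Phi c_\lambda)$ are both compact. Passing to the limit, we see that $\M{RHom}(\varinjlim c_\lambda,-)$ inverts $\bigoplus RM_k\to R\bigoplus M_k$. So $\Phi$ is strongly continuous if such colimits generate its source.

A system of sheaves is compact if each term has a transition map which factors through some $\cA_{V'}\to\cA_{V''}$ with $V'\Subset V''$, because $\M R\Gamma(\overline{V'},-)$ commutes with sums. This remains true after restriction to a closed subset, so we omit $C$ from the notation.

Take $V=X\cap(D\times W)$ in a local embedding, where $D\subset\C^m$ is a polydisc with equal radii and $\cF$ has a finite free resolution on $D\times W$. Then $\cJ_V$ is the colimit of the sheaves $\cJ_{V'}\delta$, where $V'=X\cap(D'\times W')$, $D'\Subset D$ is concentric, and $W'\Subset W$. This system is compact: for $V'\Subset V''$ and $\delta<\delta'$ the transition map factors through $\cA_{V'}\delta\to\cA_{V''}\delta$.

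Its image under $\Phi_\cF$ is a finite iterated cone of shifts of the system $\M{pr}_!(\cJ_{D'\times W'}\,\delta)$. These complexes lie in degree $m$. Their cohomology is the sheaf on $W'$ of series
\[
\textstyle\sum_{\nu\in\N^m}a_\nu\,\delta\,z^{-\nu-1},\qquad a_\nu\in\cJ_Y,
\]
such that, locally, $(t^{-|\nu|}a_\nu)$ is bounded for some $t$ smaller than the radius of $D'$. Let $N(t,W',\delta)$ be the sheaf of series for which $(t^{-|\nu|}a_\nu)$ is rapidly decreasing in $\nu$. As $t$ increases to the radius of $D$, these sheaves form a system interleaved with the previous one.

Reindex the columns by a bijection $\N\times\N^m\simeq\N$ of polynomial growth in both directions. This identifies $N(t,W',\delta)$ with $\cJ_{W'}$ as a left module. For $t<t'$, $W'\Subset W''$ and $\delta<\delta'$, the transition map is right multiplication by the diagonal matrix with entries $(\delta_l/\delta'_l)(t/t')^{|\nu|}$. This matrix belongs to $J$, so the map factors through $\cA_{W'}\to\cA_{W''}$. Hence the image system is compact, and its colimit lies in $\cD(Y)$.

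If $f$ is flat, a free resolution of $\oo_X$ remains a resolution after base change, and each $N(t,W',\delta)$ pulls back to the analogous sheaf. So the base change map is an isomorphism on the generators $\cJ_V$.
\end{proof}

\subsection{Direct images as morphisms of sheaves}
We use the following result of Efimov \cite[Theorems 0.1 and 0.2]{E}. Let $F$ be a localizing invariant commuting with filtered colimits, such as non-connective K-theory, or $\HH$ with its circle action. Then $F$ extends uniquely to a localizing invariant $F^{\M{cont}}$ of dualizable categories and strongly continuous functors. For a sheaf of rings $\cR$ on a finite-dimensional locally compact space $S$, there is a natural equivalence
\[
F^{\M{cont}}(\M D(S,\cR))\simeq\M R\Gamma_c(S,F(\cR)).
\]
On compact subsets of $S$, the left side is a sheaf with stalks $F(\cR_s)$, and the equivalence is induced by viewing perfect complexes as compact objects. It is therefore compatible with pull-backs, with products and with the classes of perfect complexes.

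Let $F^J_X$ be the fiber of $F(\cA_X)\to F(\oo_X)$. By \eqref{ses} we have $F^{\M{cont}}(\cD(S))=\M R\Gamma_c(S,F^J_X)$. The functor $\cE\mapsto\cE\langle\fs\rangle$ gives a morphism $F(\oo_X)\to F^J_X$. If $f$ is flat, Proposition \ref{sc} gives morphisms of sheaves
\begin{equation}\label{push}
f_*\colon f_!\M K^J_X\longrightarrow\M K^J_Y,\qquad f_*\colon f_!\HH^J_X\longrightarrow\HH^J_Y.
\end{equation}
As they come from functors, they commute coherently with base change, with extension by zero from open subsets of $X$, and with the circle-equivariant Dennis trace $\M K\to\HH$. By \eqref{kun}, the first one extends $f_*\colon\M K_i^Z(X)\to\M K_i(Y)$.

\begin{lemma}\label{loc}
Let $h\colon S\to Y$ be any morphism, and let $Z\subset S$ be closed and proper over $Y$. For $U$ open in $S$, let $\cP(U)$ be the category of $Y$-perfect complexes on $U$ supported in $Z$. For every finite open cover $(U_j)$ of $S$, the composition
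\[
\M K(\cP(S))\xrightarrow{\ h_*\ }\M K(Y)\longrightarrow\M R\Gamma(Y,\M K^J_Y)
\]
factors through $\lim_{I\neq\emptyset}\M K(\cP(U_I))$, where $U_I=\bigcap_{j\in I}U_j$.
\end{lemma}

\begin{proof}
For $\cF$ in $\cP(U)$, the functor $\Phi_\cF$ kills the sheaves whose restriction to $Z$ vanishes. It therefore induces strongly continuous functors $\cD(U\cap Z\cap h^{-1}C)\to\cD(C)$. These are exact in $\cF$ and natural in $U$ and $C$. We obtain a map, natural in $U$, from $\M K(\cP(U))$ to the spectrum of morphisms $h_!((\M K^J_S)_{U\cap Z})\to\M K^J_Y$. This spectrum is a sheaf in $U$. For $U=S$, evaluation on the class of $\oo_S\langle\fs\rangle|_Z$ gives the stated composition, by \eqref{kun}.
\end{proof}

\section{Deligne cohomology}\label{del}

Let $\Omega^\bullet_X$ be the complex of holomorphic K\"ahler differentials, and put $\Q(p)=(2\pi\sqrt{-1})^p\Q$. The Deligne complex is
\[
\QD p=[\Q(p)\to\oo_X\to\Omega^1_X\to\dots\to\Omega^{p-1}_X],
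\]
with $\Q(p)$ in degree zero. Its cohomology with support in $Z$ is $\M H^*_{\M D,Z}(X,\Q(p))$. It has the usual cup-product \cite{EV}, and it is the homotopy fiber product $\Q(p)\times_{\Omega^\bullet}\Omega^{\geq p}$.

We need the following property of Be\u\i linson's t-structure \cite{Be}, for sheaves and also for diagrams of sheaves.

\begin{lemma}\label{bei}
Let $F$ be a complex with a decreasing filtration indexed by $a\geq a_0$, such that $\M{gr}^aF$ lies in degrees $\leq a$. Let $C^\bullet$ be a complex in degrees $\geq a_0$, with its stupid filtration. The space of filtered morphisms $F\to C^\bullet$ is discrete. It is the set of morphisms of complexes $(\mathcal H^a\M{gr}^aF)_a\to C^\bullet$.
\end{lemma}

\begin{proof}
The complex of filtered morphisms has a complete filtration with pieces $\M{RHom}(\M{gr}^aF,C^b[-b])$, $b\geq a$. These lie in degrees $\geq b-a$. So there is no negative cohomology, and $\M H^0$ consists of the families of morphisms with $b=a$ which commute with the differentials.
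\end{proof}

\subsection{The Chern character}
The construction follows Karoubi \cite{K} and Corti\~nas--Thom \cite{CT}. Let $L^1\supset J$ be the algebra of trace class operators. Extend the trace to $\Omega^*\oplus(\Omega^*\widehat\otimes L^1)$ by zero on the first summand. The formula
\begin{equation}\label{hkr}
a_0\otimes\dots\otimes a_j\longmapsto\tfrac1{j!}\tr(a_0\,da_1\cdots da_j)
\end{equation}
defines a morphism of mixed complexes from the Hochschild complex of $\oo\oplus(\oo\,\widehat\otimes L^1)$ to $(\Omega^*,0,d)$. Its restriction to $\HH(\oo)$ along $a\mapsto ae$ is the usual Hochschild--Kostant--Rosenberg map. We combine it with the characters $\M K\to\M{HC}^-$ and $\M{KH}\to\M{HP}$, and with excision for homotopy K-theory $\M{KH}$. This gives a commutative square of sheaves on the site of all complex spaces:
\[
\begin{array}{ccc}
\M K^J&\longrightarrow&\Omega^{\geq p}[2p]\\
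\downarrow&&\downarrow\\
\M{KH}(\oo\,\widehat\otimes L^1)&\longrightarrow&\Omega^\bullet[2p].
\end{array}
\]
Signs are chosen so that vector bundles get their usual de Rham Chern character.

For a Banach algebra $B$, the spectrum $\M{KH}(B\,\widehat\otimes L^1)$ is the topological K-theory of $B$ \cite[Theorem 6.2.1]{CT}. If $B$ is commutative, this is the topological K-theory of its Gelfand spectrum. The algebras $\oo(U)$, for $U$ shrinking to a point, are interleaved with Banach algebras whose spectra shrink to that point. Hence $\M{KH}(\oo\,\widehat\otimes L^1)$ is the constant sheaf $\M{KU}$.

The bottom arrow thus comes from a map $\M{KU}\to\C[2p]$, that is, from a homomorphism $\pi_{2p}\M{KU}=\Z\to\C$. The $\Q$-line spanned by its image contains the period of $\ch_p(\oo(1))$ on $\mathbb P^p$, so this line is $\Q(p)$. The bottom arrow therefore factors through $\Q(p)[2p]$, and we obtain
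\[
r_p\colon\M K^J\longrightarrow\QD p[2p].
\]
We define $\ch_p$ as the restriction of $r_p$ to $\M K(\oo)$.

\medskip
We identify $\ch_p$ by Gillet's method \cite{Gi}. Let $\cK$ be the rank zero component of the sheaf of spaces $\Omega^\infty\M K(\oo)$. By the plus construction and homological stability for local rings \cite{NS},
\begin{equation}\label{stab}
\text{the connectivity of }\ \Q[\M{BGL}_r(\oo)]\to\Q[\cK]\ \text{ tends to infinity with }r.
\end{equation}
Here $\Q[\,\cdot\,]$ denotes the sheaf of rational chains. Let $G$ be a product of general linear groups. By \cite{Bo} and reductivity, its simplicial classifying space satisfies
\begin{equation}\label{bott}
\M H^j(\M BG,\Omega^k)=0\qquad\text{for }j\neq k,
\end{equation}
both holomorphically and algebraically over $\Q$. So $\M H^{2p}_{\M D}(\M BG,\Q(p))=\M H^{2p}(\M BG,\Q(p))$ and $\M H^{2p-1}_{\M D}(\M BG,\Q(p))=\M H^{2p-2}(\M BG,\C/\Q(p))$, and these groups stabilize with the ranks.

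It follows that a natural morphism from a finite power of $\Omega^\infty\M K(\oo)$ to $\QD p[2p]$ is determined by the topological classes it gives on the spaces $\M BG$. Hence $\ch$ is the usual Chern character, and it satisfies every identity which holds universally in topology. In particular it is multiplicative, and $\ch_1=\M c_1\circ\det$.

By \cite[Theorem 1.1]{BGMN}, the K-theory space of a stable category is functorial for polynomial functors. So the operation $\psi^2=\Sym^2-\bigwedge^2$ acts on $\M K_i^Z(X)$ and on $\Omega^\infty\M K(\oo)$. By the above, $\ch_p\circ\psi^2=2^p\ch_p$.

\subsection{The Gysin morphism}
For a commutative $\Q$-algebra $R$ there is a natural decomposition $\HH(R)=\bigoplus_j\HH^{(j)}(R)$ into complexes of $R$-modules \cite[\S\S4.5--4.6]{Lo}. The summand $\HH^{(j)}(R)$ lies in degrees $\leq-j$, and $\pi_j\HH^{(j)}(R)$ is the module $\Omega^j_{R/\Q}$ of algebraic differentials. Connes' operator raises $j$ by one. We write $\Omega^j_{X/\Q}$ for $\Omega^j_{\oo_X/\Q}$. This sheaf surjects onto $\Omega^j_X$.

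Let $f$ be flat of relative dimension $n$. By Lemma \ref{van}, the morphisms \eqref{push} and \eqref{hkr} give
\[
\Psi_f\colon\M R^nf_!\Omega^{j+n}_{X/\Q}=\pi_jf_!\HH^{(j+n)}(\oo_X)\longrightarrow\pi_j\HH^J_Y\longrightarrow\Omega^j_Y.
\]
These maps have three properties.

\smallskip
(a) They commute with base change and with extension by zero.

(b) They are linear over $\Omega^*_{Y/\Q}$, since $\Phi_{\oo_X}$ is linear over the functions on $Y$.

(c) Let $X=D\times Y$ with $D$ a polydisc, and let $z=w$ be a section. Let $\kappa$ be the class of the Koszul complex of $z-w$ in $\pi_0f_!\HH(\oo_X)$. It is pulled back from the class of the origin of $\mathbb A^n_\Q$, so it is the \v Cech class $\pm\prod_k d(z_k-w_k)/(z_k-w_k)$. Then $\Psi_f(\kappa\eta)=\eta|_{z=w}$ for every $\eta$ in $\Omega^*_{\oo(X)/\Q}$. Indeed, tensoring with the Koszul complex and applying $f_!$ is the functor of restriction to the section.

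\smallskip
If $X$ and $Y$ are manifolds, the direct image of currents gives maps $\int_f\colon\M R^nf_!\Omega_X^{j+n}\to\Omega^j_Y$ commuting with $d$. We use the usual normalization, with the factor $(2\pi\sqrt{-1})^{-n}$, for which $\int_f\kappa=1$.

\begin{lemma}\label{res}
If $f$ is a flat morphism of manifolds, $\Psi_f$ is induced by $\int_f$.
\end{lemma}

\begin{proof}
Put $\varrho=\Psi_f-\int_f$. A local section of $\M R^nf_!$ comes from a class whose support is proper over $Y$. By Sard's theorem, $f$ is a submersion along this support over a dense open subset of $Y$. Since $\Omega^j_Y$ is locally free, we may assume that $f$ is a submersion. By Lemma \ref{van}, we may then assume that $X=D\times Y$ and consider only classes $\alpha\eta$, with $\alpha$ in $\M R^nf_!\oo_X$ and $\eta$ in $\Omega^*_{\oo(X)/\Q}$. For such projections, $\varrho$ satisfies (a) and (b), and $\varrho(\kappa\eta)=0$ by Cauchy's formula.

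Let $\alpha_t$ depend holomorphically on an auxiliary parameter $t$, and add $t$ to the base. Expand $\alpha_t$ to any finite order at any point. By (a) and (b), the form $\varrho(\alpha_t\eta)$ contains no $dt$, and its Taylor coefficients are the forms $\varrho(\alpha'\eta)$, where $\alpha'$ runs over the Taylor coefficients of $\alpha_t$.

Apply this to $\alpha_w=\prod_k(z_k-w_k)^{-1}$, with $w$ in $D$. We get
\[
0=\varrho(\kappa\eta)=\sum_{I\subset\{1,\dots,n\}}\pm\,dw_I\wedge\varrho(\alpha_w\,dz_{I^c}\,\eta).
\]
The coefficient of $dw_1\cdots dw_n$ gives $\varrho(\alpha_w\eta)=0$. Expanding at $w=0$, we find $\varrho(z^{-\nu-1}\eta)=0$ for all $\nu$.

Now let $\alpha=\sum a_\nu z^{-\nu-1}$ be arbitrary. Locally on $Y$, the family $\alpha_t=\sum a_\nu t^{|\nu|}z^{-\nu-1}$ is holomorphic on a disc of radius greater than one, and its Taylor coefficients at $0$ are finite sums. Hence $\varrho(\alpha_t\eta)=0$, and we put $t=1$.
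\end{proof}

Let $f$ be flat l.c.i. Locally $Y$ is closed in a manifold $U$, and $X$ is defined in $Y\times\C^{n+c}$ by $c$ equations $g_1,\dots,g_c$. Extend them to a small open subset $X'$ of $U\times\C^{n+c}$. The map $f'\colon X'\to Y'=U\times\C^c$, $(u,z)\mapsto(u,g(u,z))$, has fibers of dimension $n$, so it is flat. Its base change to $Y\times\{0\}$ is $f$. We call such a flat morphism of manifolds a \emph{local model} of $f$.

\begin{proposition}\label{gys}
Let $f$ be flat l.c.i.\ of relative dimension $n$.

\emph{(i)} There are unique morphisms $\int_f\colon\M R^nf_!\Omega_X^{j+n}\to\Omega_Y^j$ which are induced by $\int_{f'}$ in every local model. They commute with $d$ and with base change, and they induce $\Psi_f$.

\emph{(ii)} They lift to a filtered morphism $f_!\Omega_X^{\geq\bullet+n}[2n]\to\Omega_Y^{\geq\bullet}$, whose underlying morphism restricts to $f_!\Q(n)[2n]\to\Q$. Both lifts are unique up to contractible choice.
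\end{proposition}

\begin{proof}
(i) In a local model, $\Omega_X^*=\Omega^*_{X'}\otimes_{\Omega^*_{Y'}}\Omega^*_Y$ (underived tensor product). By right exactness and linearity, $\int_{f'}$ descends to $\M R^nf_!\Omega_X^{j+n}$. The maps $\Omega^*_{X'/\Q}|_X\to\Omega^*_{X/\Q}\to\Omega^*_X$ are onto, and they remain so after applying $\M R^nf_!$. By (a) and Lemma \ref{res}, the descended map induces $\Psi_f$, and this characterizes it. The local maps therefore agree on overlaps, and they glue by Lemma \ref{van}. They commute with $d$ because $\int_{f'}$ does, and with base change because $\Psi_f$ does.

(ii) The filtered lift is given by Lemmas \ref{van} and \ref{bei}. The complex $f_!\Q(n)[2n]$ lies in degrees $\leq0$, and the cone $\Omega_Y^\bullet/\Q$ lies in degrees $\geq0$. So we only have to check that $\M R^{2n}f_!\Q(n)\to\oo_Y$ has rational constant values. This is local on $X$, and can be checked in a local model. There the image consists of locally constant functions. Their value at a general point is the integral of a rational class over the smooth part of a fiber, so it is rational.
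\end{proof}

Taking fiber products, we obtain the Gysin morphism
\[
f_*\colon f_!\,\QD{p+n}[2n]\longrightarrow\QD p.
\]
By uniqueness, it commutes coherently with base change, and for manifolds it is the morphism defined by currents.

\subsection{Classes of top weight}
Let $G$ be a product of general linear groups. A virtual representation $\xi$ of $G$ with rational coefficients defines a morphism $\Q[\M BG(\oo_X)]\to\M K^J_X\otimes\Q$, which we also call $\xi$.

\begin{proposition}\label{top}
Let $f$ be flat l.c.i.\ of relative dimension $n$, and put $q=p+n$. Suppose that $\ch_j(\xi)=0$ in $\M H^{2j}(\M BG,\Q(j))$ for $j<q$. Then the two morphisms
\[
r_p\circ f_*\circ\xi,\quad f_*\circ r_q\circ\xi\ \colon\ f_!\,\Q[\M BG(\oo_X)]\longrightarrow\QD p[2p]
\]
are equal in the derived category of $Y$.
\end{proposition}

\begin{proof}
Let $\Delta^k\subset\C^k$ be the real simplex. For a sheaf $F$ on the site of complex spaces, restrict $F_{X\times\C^k}$ to $X\times\Delta^k$, and let $F_{X,k}$ be the direct image on $X$. This is a simplicial object in $k$. As $\Delta^k$ is compact and convex, $\oo_{X,k}$ and $\Omega^j_{X,k}$ are ordinary sheaves. Put $B_k=\Q[\M BG(\oo_{X,k})]$. Both direct images commute with base change, so the difference of our two morphisms is the term $k=0$ of a simplicial morphism
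\[
d_\xi\colon f_!B_\bullet\longrightarrow\QD p_{Y,\bullet}[2p].
\]

\emph{Step 1: the Hodge component.} Consider the subcomplex
\[
W(R)=\prod_{a\geq0}\ \bigoplus_{j\geq q+a}\HH^{(j)}(R)[-2a]
\]
of $\M{HC}^-(R)$, filtered by $a$. It is the direct factor formed by the components of weight $j-a\geq q$. By Lemma \ref{van}, $f_!\,\M{gr}^aW(\oo_{X,k})$ lies in degrees $\leq a-p$, and its top cohomology is $\M R^nf_!\Omega^{q+a}_{\oo_{X,k}/\Q}$.

We have two filtered simplicial morphisms $f_!W(\oo_{X,\bullet})\to\Omega^{\geq p}_{Y,\bullet}[2p]$. The first applies \eqref{push} and then \eqref{hkr}. The second applies \eqref{hkr} and then the morphism of Proposition \ref{gys}(ii). On the top cohomology of the graded pieces they are given by $\Psi$ and $\int$ for $f\times\M{id}_{\C^k}$, which agree. Lemma \ref{bei}, for simplicial sheaves, gives a homotopy between them. We fix it; it does not depend on $G$ or $\xi$.

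Evaluate $\M K\otimes\Q$, $\M{HC}^-$ and $W$ on the simplicial $\Q$-scheme $\M BG$. By \eqref{bott}, the factor of $\M{HC}^-(\M BG)$ complementary to $W(\M BG)$ has $\pi_1=0$ and $\pi_0=\prod_{j<q}\M H^{2j}_{\M{dR}}(\M BG)$. By hypothesis, $\xi$ therefore has a unique lift to
\[
\pi_0\bigl((\M K\otimes\Q)(\M BG)\times_{\M{HC}^-(\M BG)}W(\M BG)\bigr).
\]
This lift and the fixed homotopy trivialize the image of $d_\xi$ in $\Omega^{\geq p}_{Y,\bullet}[2p]$. So they lift $d_\xi$ to
\[
\varepsilon_\xi\colon f_!B_\bullet\longrightarrow(\Omega^\bullet/\Q(p))_{Y,\bullet}[2p-1].
\]
By uniqueness of the lift of $\xi$, the homotopy class of $\varepsilon_\xi$ is linear in $\xi$ and natural in $G$.

\smallskip
\emph{Step 2: rigidity.} By the Poincar\'e lemma in the variables of $\C^k$, the target of $\varepsilon_\xi$ is the constant simplicial object $\mathcal Q=(\Omega_Y^\bullet/\Q(p))[2p-1]$. So $\varepsilon_\xi$ is a morphism $f_!|B_\bullet|\to\mathcal Q$, where the bars denote geometric realization.

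We claim that $|B_\bullet|$ is the constant sheaf given by the rational singular chains of the topological space $\M BG$. Let $O$ be an open subset of an affine space, such as a power of $G$, and let $x$ be a point of $X$. The stalk at $x$ of $|\Q[O(\oo_{X,\bullet})]|$ is the complex of chains on germs of holomorphic maps $X\times\C^k\to O$ along $\{x\}\times\Delta^k$. By barycentric subdivision, it can be computed with simplices subordinate to any open cover of $O$. By the prism operator of a linear homotopy, it is quasi-isomorphic to $\Q$ when $O$ is convex and non-empty. So restriction to $\{x\}\times\Delta^k$ is a quasi-isomorphism onto the singular chains of $O$. The same holds for the constant subsheaf spanned by the germs independent of $X$. This proves the claim.

We can now regard $\varepsilon_\xi$ as a family of classes
\[
\varepsilon_\xi^j\in\M H^{2j}(\M BG,\Q)\otimes\M{Hom}(f_!\Q_X[2j],\mathcal Q),\qquad j\geq0.
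\]

\emph{Step 3: vanishing.} If $j\geq q$, the complex $f_!\Q_X[2j]$ lies in degrees $\leq-2p$, while $\mathcal Q$ lies in degrees $\geq1-2p$. So $\varepsilon^j_\xi=0$.

Let $j<q$. Restriction to a maximal torus is injective on $\M H^*(\M BG,\Q)$, so we may assume that $G$ is a torus. Then $\xi$ lies in the $q$-th power of the augmentation ideal, which is spanned by the products $\prod_{l=1}^q(\chi_l-1)$, where the $\chi_l$ are characters. By linearity and naturality, we may assume that $G=\mathbb G_m^q$, that the $\chi_l$ are its coordinates, and that $\xi$ is this product. Now $\xi$ vanishes on each subtorus $\chi_l=1$. So $\varepsilon_\xi^j$, a polynomial of degree $j$ in the classes $\M c_1(\chi_l)$, is divisible by each of these $q$ variables. It is therefore zero.

Thus $\varepsilon_\xi=0$, and $d_\xi=0$.
\end{proof}

\section{The second Adams operation}\label{ad}

Let $f$ and $Z$ be as in Theorem \ref{main}, and put $\M L=\M L_{X/Y}$.

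\begin{proposition}\label{arr}
For $x$ in $\M K_i^Z(X)$, consider the power series
\[
H(t)=\sum_{k\geq0}\ch_p\bigl(f_*(\psi^2x\cdot\Sym^k\M L)\bigr)\,t^k
\]
with coefficients in $\M H^{2p-i}_{\M D}(Y,\Q(p))$. It is a polynomial divided by a power of $1-t$, and $H(-1)=2^p\,\ch_p(f_*x)$.
\end{proposition}

Put $X^{(2)}=X\times_YX$. Let $\iota\colon X\to X^{(2)}$ be the diagonal and $\sigma$ the exchange of the factors. Let $\pi\colon X^{(2)}\to S$ be the quotient by $\sigma$, and $h\colon S\to Y$ the projection.

We use the derived adic filtration of a surjection $A\to B$ of commutative $\Q$-algebras; see \cite[\S3]{Ma} and \cite[\S2]{BMN}. It is a functorial multiplicative filtration $(\cI^k)_{k\in\Z}$ by complexes, with $\cI^k=A$ for $k\leq0$ and with $\cI^1$ the kernel. Its graded pieces are $\Sym^k_B(\M L_{B/A}[-1])$. As a functor to filtered algebras it preserves homotopy colimits. It is the ordinary adic filtration when the kernel is generated by a regular sequence.

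Apply this to $\oo_{X^{(2)}}\to\iota_*\oo_X$, and put $\cR=\bigoplus_{k\in\Z}\cI^k$. As $f$ is flat, the cotangent complex of $\iota$ is $\M L[1]$. So there are equivariant triangles
\begin{equation}\label{tri}
\cI^{k+1}\longrightarrow\cI^k\longrightarrow\iota_*\Sym^k\M L\qquad(k\geq0).
\end{equation}
In particular every $\cI^k$ is $Y$-perfect. Anti-invariant functions are sections of $\cI^1$, and we view them as elements of degree one of $\cR$.

\begin{lemma}\label{rees}
The involution acts on $\Sym^k\M L$ by $(-1)^k$. Moreover, there are an integer $m$ and a finite open cover $(U_j)$ of $S$ with the following property: over each $U_j$ there are $m$ anti-invariant functions whose Koszul complex on $\cR$ is acyclic in all large graded degrees.
\end{lemma}

\begin{proof}
Locally write $X=\{g=0\}$ in $Y\times\C^{n+c}$. On $Y\times\C^{n+c}\times\C^{n+c}$, put $u=z'-z$ and $g^\pm=g(z')\pm g(z)$. The sequences $u$ and $(g^+,g^-)$ are regular, and $g^+$ is regular modulo $u$. So our surjection is the derived base change of $\oo\to\oo/(u)$ along the morphism of pairs
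\[
(\Q[g^+,g^-]\to\Q[g^+])\longrightarrow(\Q\to\Q).
\]
Let $\cR_0=\bigoplus_{k\in\Z}(u)^k$ be the ordinary extended Rees algebra. Then $\cR$ is, equivariantly, the Koszul complex on $\cR_0$ of the elements $g^+$, of degree $0$, and $g^-$, of degree $1$. In particular $\M L$ is generated by the symbols of $u$ and $g^-$, which are anti-invariant. This gives the first assertion.

Since $u$ is regular, the Koszul complex of $u$ on $\cR_0$ is acyclic in positive graded degrees. So the Koszul complex of $u$ on $\cR$ is acyclic in graded degrees greater than $c$. Away from the diagonal, $\cI^k=\oo$ for all $k$. There we use the function equal to $1$ on one sheet and to $-1$ on the other.

The integers $c$ can be bounded, because $X$ has bounded embedding dimension. Adding zero functions, we get a uniform $m$. Finally, $S$ has finite covering dimension, so our cover has a refinement consisting of finitely many families of disjoint open sets. Take the union of each family.
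\end{proof}

\begin{proof}[Proof of Proposition \ref{arr}]
For an equivariant complex $\cF$ on $X^{(2)}$, put $\tau(\cF)=[(\pi_*\cF)^+]-[(\pi_*\cF)^-]$. We use the same notation in higher K-theory. The polynomial functor $\cE\mapsto\cE\boxtimes\cE$ sends $x$ to a class $y$ in the $i$-th K-group of equivariant perfect complexes on $X^{(2)}$ supported in $Z\times_YZ$. Put
\[
\varphi(k)=(-1)^k\,\ch_p\bigl(h_*\tau(y\otimes\cI^k)\bigr).
\]
The K\"unneth isomorphism $h_*\pi_*(\cE\boxtimes\cE)\simeq f_*\cE\otimes f_*\cE$ is equivariant and natural in $\cE$. Hence
\begin{equation}\label{e1}
\varphi(0)=\ch_p(\psi^2f_*x)=2^p\,\ch_p(f_*x).
\end{equation}
Likewise $\iota^*(\cE\boxtimes\cE)=\cE\otimes\cE$. So \eqref{tri} and Lemma \ref{rees} give
\begin{equation}\label{e2}
\varphi(k)+\varphi(k+1)=\ch_p\bigl(f_*(\psi^2x\cdot\Sym^k\M L)\bigr).
\end{equation}

We claim that $\varphi(k)$ is a polynomial in $k$ for large $k$. Twist the involution on $\cI^k$ by $(-1)^k$. For $U$ open in $S$, let $\cB(U)$ be the graded symmetric $\Q$-algebra on the space of anti-invariant functions on $\pi^{-1}U$. It acts on $\cR$, and it commutes with the twisted involution.

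Consider the perfect graded $\cB(U)$-modules $P$ such that $(P\otimes_{\cB(U)}\cR)_k$ vanishes on $\pi^{-1}U$ for all large $k$. They form a thick subcategory stable under shifts of the grading, hence a tensor ideal. Let $\cC(U)$ be the quotient category. Then $U\mapsto\M K(\cC(U))$ is a presheaf of commutative ring spectra.

Let $\zeta$ be the class of $\cB(-1)$. The Koszul complex of $m$ elements of degree one has class $(1-\zeta)^m$. By Lemma \ref{rees}, this class vanishes in every $\M K_0(\cC(U_j))$. For a fiber product of ring spectra, the kernel of $\pi_0(E_1\times_{E_{12}}E_2)\to\pi_0E_1\times\pi_0E_2$ has square zero. By induction on the number of open sets, there is an integer $N$ such that
\begin{equation}\label{nil}
(1-\zeta)^N=0\quad\text{in}\quad\pi_0\lim_{I\neq\emptyset}\M K(\cC(U_I)).
\end{equation}

Let $\cP(U)$ be as in Lemma \ref{loc}, for the support $\pi(Z\times_YZ)$. Consider the two functors
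\[
(P,\cF)\longmapsto\bigl(\pi_*(\cF\otimes(P\otimes_{\cB(U)}\cR)_k)^\pm\bigr)_k,
\]
where the signs refer to the twisted involution. They take values in $\varinjlim_{k_0}\prod_{k\geq k_0}\cP(U)$, and they factor through $\cC(U)$ in the first variable. Their difference, evaluated on $y$, is a map
\[
\Sigma^i\,\M K(\cC(U))\longrightarrow\varinjlim_{k_0}\prod_{k\geq k_0}\M K(\cP(U)),
\]
natural in $U$. It sends $\zeta^l$ to the sequence $(-1)^{k-l}\tau(y\otimes\cI^{k-l})$. The limit over $I$ is finite, so it commutes with the colimit over $k_0$. By \eqref{nil} and Lemma \ref{loc},
\[
\textstyle\sum_l(-1)^l\binom Nl\varphi(k-l)=0\qquad\text{for large }k.
\]
This proves the claim.

The series $F(t)=\sum_{k\geq0}\varphi(k)t^k$ is thus a polynomial divided by $(1-t)^N$. By \eqref{e2} we have $(1+t)F(t)-\varphi(0)=tH(t)$. So $H$ has the required form, and $H(-1)=\varphi(0)$. We conclude by \eqref{e1}.
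\end{proof}

\section{Proof of the theorems}\label{pf}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $Y$ is connected. A connected component of $X$ on which $x$ has non-zero rank is contained in $Z$. It is proper and open over $Y$, so it maps onto $Y$, and there are only finitely many such components. It is therefore enough to treat two cases:

\smallskip
-- First case: $x$ has rank zero. This includes the case $i>0$.

-- Second case: $Z=X$, $i=0$ and $x=1$.

\smallskip
Let $\Lambda=\Q[\gamma^j(a),\gamma^j(b):j\geq1]$ be the free $\lambda$-ring on two elements $a$, $b$ of rank zero. Give $\gamma^j$ the weight $j$, and let $\Lambda^j$ be spanned by the monomials of weight at least $j$. Put $\Lambda_b=\Q[\gamma^j(b):j\geq1]$. In the first case, let $M$ be the ideal generated by the $\gamma^j(a)$. In the second, let $M=\Lambda_b$. Put $M^j=M\cap\Lambda^j$. The operation $\psi^2$ preserves $M^j$ and acts by $2^j$ on $M^j/M^{j+1}$.

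Each integral element of $\Lambda$ is represented by a polynomial functor of two perfect complexes, namely a sum of shifts of products of Schur functors. For elements of the ideal generated by the $\gamma^j(a)$, we can take this functor to vanish wherever its first argument does. Put $\ell=[\M L]-n$. By \cite{BGMN}, evaluation at $(x,\ell)$ in the first case, or at $\ell$ in the second, gives a map
\[
\ev\colon M\longrightarrow\M K_i^Z(X)\otimes\Q.
\]
It is $\Lambda_b$-linear and commutes with $\psi^2$, since in characteristic zero these identities come from isomorphisms of Schur functors. Its image contains $x$, as $\ev(a)$ or as $\ev(1)$. Put $q=p+n$, and define linear maps on $M$ by
\[
\alpha(P)=\ch_p(f_*\ev P),\qquad\beta(P)=f_*[\ch(\ev P)\,\td(\M T_{X/Y})]_q.
\]
We show that $\alpha=\beta$.

\smallskip
\emph{The two maps agree on $M^q$.} The difference $[(x,\ell)]-[(0,\ell)]$ in the first case, or $[(0,\ell)]$ in the second, is an element $s$ of $\pi_i\M R\Gamma_Z(X,\Q[\cK\times\cK])$. Each $P$ in $M$ defines a morphism $\Q[\cK\times\cK]\to\M K(\oo_X)\otimes\Q$, which sends $s$ to the image of $\ev P$. The functor $\M R\Gamma_Z(X,-)$ has finite cohomological dimension. So by \eqref{stab}, $s$ lifts to $\Q[\M BG(\oo_X)]$, where $G=\M{GL}_r\times\M{GL}_r$ and $r$ is large.

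On $\M BG$, the element $P$ is the virtual representation $P(V_1-r,V_2-r)$, where $V_1$ and $V_2$ are the standard representations. If $P$ lies in $M^j$, its Chern character vanishes in weights smaller than $j$, and so does $\ch(\ev P)$. As $Z$ is proper over $Y$, the lift of $s$ gives a section of $f_!\Q[\M BG(\oo_X)]$, to which we apply Proposition \ref{top}. For $P$ in $M^q$ we get
\[
\alpha(P)=f_*\ch_q(\ev P)=\beta(P).
\]
In particular, $\alpha$ and $\beta$ vanish on $M^{q+1}$.

\smallskip
\emph{The two maps satisfy the same functional equation.} In $\Lambda_b[[t]]$ we have
\[
\sum_{k\geq0}\Sym^k(n+b)\,t^k=(1-t)^{-n}\Bigl(\sum_{j\geq0}\gamma^j(b)\Bigl(\frac{-t}{1-t}\Bigr)^j\Bigr)^{-1}.
\]
Modulo $\Lambda^{q+1}$, this is a rational function whose only pole is at $t=1$. Its value at $t=-1$ is $\theta^{-1}$, where $\theta=2^n\sum_j2^{-j}\gamma^j(b)$. Let $\Theta$ be the endomorphism $P\mapsto\theta^{-1}\psi^2P$ of $M/M^{q+1}$. Proposition \ref{arr}, applied to $\ev P$, says that
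\[
\alpha\circ\Theta=2^p\alpha.
\]
Let $\psi$ be the ring endomorphism of Deligne cohomology which multiplies weight $j$ by $2^j$. The class $\theta$ is multiplicative, and it equals $1+\mathcal L$ on a line bundle $\mathcal L$. So the identity
\[
\frac{2t}{1-e^{-2t}}=\frac2{1+e^{-t}}\cdot\frac t{1-e^{-t}}
\]
gives $\ch(\theta(\ell))^{-1}\td(\M T_{X/Y})=2^{-n}\psi(\td(\M T_{X/Y}))$ in weights at most $q$. Therefore
\[
\beta\circ\Theta=2^{q-n}\beta=2^p\beta.
\]

The difference $\alpha-\beta$ is defined on $M/M^q$, and it kills the image of $\Theta-2^p$. On $M^j/M^{j+1}$ the operator $\Theta$ acts by $2^{j-n}$, which differs from $2^p$ when $j<q$. So $\Theta-2^p$ is invertible on $M/M^q$, and $\alpha=\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Take $Z=X$, $i=0$ and $p=1$ in Theorem \ref{main}, and use $\ch_1=\M c_1\circ\det$. By the exponential sequence, $\QD1\simeq(\oo_Y^*\otimes\Q)[-1]$. If $Y$ is compact, cohomology commutes with $\otimes\,\Q$, so $\M H^2_{\M D}(Y,\Q(1))=\M{Pic}(Y)\otimes\Q$.
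\end{proof}

\begin{proof}[Proof of Theorem \ref{man}]
We use the standard properties of the Gysin morphisms defined by currents on manifolds (see \cite{EV}, \cite{G1}). They are functorial, they respect supports, and they satisfy the projection formula. The class of the zero locus of a transverse section of a bundle is its top Chern class.

Let $j\colon X\to P=X\times Y$ be the graph of $f$, with image $\Gamma$ and normal bundle $N=f^*\M T_Y$. We first show, by the classical deformation to the normal cone, that
\begin{equation}\label{imm}
\ch(\oo_\Gamma)=j_*\,\td(N)^{-1}
\end{equation}
in cohomology with support in $\Gamma$. Let $\widetilde P$ be the blow-up of $P\times\mathbb P^1$ along $\Gamma\times\{\infty\}$, and let $\rho\colon\widetilde P\to P$ be the projection. Let $c$ be the Chern character, with supports, of the structure sheaf of the strict transform of $\Gamma\times\mathbb P^1$.

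The fiber $P$ over $0$ is linearly equivalent to the sum of the exceptional divisor $E=\mathbb P(N\oplus\oo)$ and of a divisor disjoint from this strict transform. So $\rho_*(c\cdot[P])=\rho_*(c\cdot[E])$ with support in $\Gamma$. The left side is $\ch(\oo_\Gamma)$. The right side is $j_*\varpi_*\ch(\oo_{\Gamma_0})$, where $\varpi\colon E\to X$ is the projection and $\Gamma_0$ is the zero section. Now $\Gamma_0$ is the zero locus of a transverse section of the universal quotient bundle $Q$, and $Q|_{\Gamma_0}=N$. The Koszul resolution gives $\ch(\oo_{\Gamma_0})=[\Gamma_0]\,\td(Q)^{-1}$. This proves \eqref{imm}.

The projection $P\to Y$ is smooth, and $\Gamma$ is proper over $Y$. Apply Theorem \ref{main} to $j_*x=\M{pr}_X^*x\cdot[\oo_\Gamma]$. Using \eqref{imm}, we obtain
\[
\ch(f_*x)=\M{pr}_{Y*}\bigl(\M{pr}_X^*(\ch(x)\,\td(\M T_X))\cdot j_*\td(N)^{-1}\bigr)=f_*\bigl(\ch(x)\,\td(\M T_X)\bigr)\,\td(\M T_Y)^{-1}.\qedhere
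\]
\end{proof}

\end{document}
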